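\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\usepackage[a4paper,margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
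\allowdisplaybreaks

\begin{document}
\title[Mass-critical NLS outside an obstacle]{Scattering below the ground state for mass-critical NLS outside a strictly convex obstacle when $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $i\partial_tu+\Delta u=\pm|u|^{4/d}u$ outside a smooth strictly convex obstacle in $\R^d$, $d\ge3$, with the Dirichlet condition. In the focusing case we prove global well-posedness and scattering for all $L^2$ data whose mass is less than that of the Euclidean ground state. In the defocusing case there is no restriction on the mass. No symmetry or additional regularity is assumed.

Liu, Miao and Zheng observed that a localized inhomogeneity pins the minimal counterexample in phase space, so that a classical Morawetz estimate can exclude it. We show that an obstacle has the same effect. The minimal counterexample is attached to the obstacle, to a flat wall, or to a uniformly accelerating wall which describes glancing rays. The linear input is that Dirichlet waves have bounded quadratic variation relative to the free flow, which we prove without a parametrix. As a by-product, focusing solutions on $\R^d$ that are odd in one variable scatter below twice the ground state mass.
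\end{abstract}
\maketitle

\section{Introduction}
We study the mass-critical nonlinear Schr\"odinger equation in an exterior domain,
\begin{equation}\label{nls}
\begin{cases}
i\partial_tu+\Delta u=F(u):=\mu|u|^{\frac4d}u,\qquad (t,x)\in\R\times\Omega,\\
u|_{\partial\Omega}=0,\qquad u|_{t=0}=u_0\in L^2(\Omega),
\end{cases}
\end{equation}
where $d\ge3$ and $\Omega=\R^d\setminus\Theta$. The obstacle $\Theta$ is a compact convex body whose boundary $\Sigma$ is smooth and has positive principal curvatures. We place the origin in its interior. The equation is \emph{focusing} if $\mu=-1$ and \emph{defocusing} if $\mu=+1$. Let $\Delta_\Omega$ be the Dirichlet Laplacian and put
\[
p=\frac{2(d+2)}d,\qquad S_I(u)=\int_I\int|u|^p\,dx\,dt,\qquad M(u)=\int|u(t,x)|^2dx .
\]

\begin{defn}[Strong solution]
A solution of \eqref{nls} on an interval $I$ is a function that belongs to $C_tL^2_x\cap L^p_{t,x}$ on compact subintervals and satisfies
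\[
u(t)=e^{i(t-t_0)\Delta_\Omega}u(t_0)-i\int_{t_0}^te^{i(t-s)\Delta_\Omega}F(u(s))\,ds\qquad(t,t_0\in I).
\]
It is \emph{maximal} if it has no extension to a larger interval.
\end{defn}

\begin{defn}[Blow up]
A solution blows up forward in time if $S_{[t_0,\sup I)}(u)=\infty$ for some $t_0\in I$. Backward blow up is defined in the same way.
\end{defn}

The mass $M(u)$ is conserved. When there is no obstacle, $M$ and $S$ are invariant under the scaling of the equation, and the large data theory is known. Let $Q$ be the positive radial $H^1$ solution of $\Delta Q+Q^{1+4/d}=Q$. Weinstein \cite{We} proved that
\begin{equation}\label{GN}
\frac d{d+2}\|f\|_{p}^p\le\Big(\frac{M(f)}{M(Q)}\Big)^{2/d}\|\nabla f\|_2^2,\qquad f\in H^1(\R^d).
\end{equation}
Set $M_*=M(Q)$ if $\mu=-1$ and $M_*=\infty$ if $\mu=+1$. After the radial results \cite{KTV,KVZ,TVZ}, Dodson obtained the following theorem. For the uniformity of the bound, see also \cite{TVZmin}.

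\begin{thm}[\cite{D1,D2}]\label{T:Dodson}
Let $m<M_*$. Every maximal solution of $i\partial_tu+\Delta u=F(u)$ on $\R^d$ with $M(u)\le m$ is global, and $S_\R(u)\le L_{\R^d}(m)<\infty$.
\end{thm}

Let us recall what is known in exterior domains. Burq, G\'erard and Tzvetkov \cite{BGT} established local smoothing outside nontrapping obstacles. Ivanovici \cite{Iv} proved the non-endpoint Strichartz estimates without loss outside a strictly convex obstacle, and these solve \eqref{nls} for small data. Large data scattering has been studied at higher regularity. Table \ref{tab} lists results for $H^1_0$ data in three dimensions, and we refer to \cite{LSZ} for more recent work on the defocusing problem.

\begin{table}[h]
\centering
\caption{Large data scattering outside an obstacle, $d=3$}\label{tab}
\begin{tabular}{|c|c|c|}\hline
equation & obstacle & reference\\\hline
defocusing cubic & star-shaped & Planchon--Vega \cite{PV}\\\hline
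focusing cubic, below threshold & strictly convex & Killip--Visan--Zhang \cite{KVZ3}\\\hline
defocusing quintic, radial & ball & Li--Smith--Zhang \cite{LiSZ}\\\hline
defocusing quintic & strictly convex & Killip--Visan--Zhang \cite{KVZ5}\\\hline
\end{tabular}
\end{table}

In $L^2$ one meets an additional difficulty, caused by Galilean invariance. A bubble of any size may hit or graze the obstacle at any speed. We know of no published large data theorem for \eqref{nls} in $L^2(\Omega)$. Our main result is that Theorem \ref{T:Dodson} holds outside the obstacle, with the same threshold.

\begin{thm}\label{T:main}
Let $d\ge3$, $\mu=\pm1$ and $m<M_*$. If $M(u_0)\le m$, then \eqref{nls} has a unique global solution, and $S_\R(u)\le C(m,\Theta)$. Moreover, $e^{-it\Delta_\Omega}u(t)$ converges in $L^2(\Omega)$ as $t\to\pm\infty$, and $e^{-it\Delta}1_\Omega u(t)$ converges in $L^2(\R^d)$.
\end{thm}

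\begin{rem}
The focusing threshold is sharp for this bound. Suppose that $C(m,\Theta)$ stayed bounded as $m\uparrow M(Q)$, and take the data $(1-\frac1n)1_\Omega Q(\cdot-x_n)$ with $|x_n|\to\infty$. Lemma \ref{L:limit} below would then give $S_\R(e^{it}Q)<\infty$, which is false.
\end{rem}

The proof gives the same bound for two Dirichlet problems on $\R^d_+=\{x_d>0\}$, which appear as limits of \eqref{nls}:
\begin{equation}\label{half}
i\partial_tu+\Delta u+\kappa x_du=F(u),\qquad u|_{x_d=0}=0,\qquad\kappa\in\{0,1\}.
\end{equation}
The case $\kappa=1$ is a Schr\"odinger version of Friedlander's model of a glancing ray \cite{Fr}. The focusing case $\kappa=0$ does not follow from Theorem \ref{T:Dodson}, because odd reflection doubles the mass. It yields the following statement on the whole space.

\begin{cor}\label{C:odd}
Let $d\ge3$ and $\mu=-1$. If $u_0\in L^2(\R^d)$ is odd in $x_d$ and $M(u_0)<2M(Q)$, then the solution on $\R^d$ is global and scatters.
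\end{cor}

We use the concentration compactness and rigidity method \cite{KM,TVZmin}. The guiding idea comes from the work of Liu, Miao and Zheng \cite{LMZ} on the nonlinearity $|x|^{-b}|u|^{(4-2b)/d}u$; see also \cite{MMZ}. A bubble that leaves the inhomogeneity, in position or in frequency, obeys an equation for which scattering is known. Hence the minimal counterexample cannot leave, and no interaction Morawetz estimate is needed. Liu \cite{Liu} has recently applied this idea to the inverse-square potential. To state its form for an obstacle we need a definition.

\begin{defn}[Almost periodicity along the wall]
A solution of \eqref{half} is \emph{almost periodic} if there are $N(t)>0$ and vectors $x(t),\xi(t)$ orthogonal to $e_d$ such that the functions
\begin{equation}\label{ap}
N(t)^{-d/2}e^{-ix\cdot\xi(t)/N(t)}u\big(t,x(t)+x/N(t)\big)
\end{equation}
form a precompact subset of $L^2(\R^d_+)$.
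\end{defn}

\begin{thm}[Three scenarios for blowup]\label{T:red}
Suppose that the spacetime bound of Theorem \ref{T:main} fails for \eqref{nls} or for \eqref{half}. Then there is a solution $u$ with $0<M(u)<M_*$ which blows up in both time directions and is of one of the following kinds.
\begin{enumerate}
\item (Obstacle) $u$ is a global solution of \eqref{nls}, and $\{u(t)\}$ is precompact in $L^2(\Omega)$.
\item (Accelerating wall) $u$ is a global almost periodic solution of \eqref{half} with $\kappa=1$, and $N(t)\equiv1$.
\item (Flat wall) $u$ is an almost periodic solution of \eqref{half} with $\kappa=0$. It is defined on $[0,\infty)$, and $N(t)\le1$ there.
\end{enumerate}
\end{thm}

The tool that excludes these solutions is a version of Dodson's long time Strichartz estimate \cite{D1}. We state it for increments of $u$, which avoids frequency projections on a domain. Time increments were used for this purpose in \cite{Liu}.

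\begin{prop}\label{P:long}
Let $u$ be given by Theorem \ref{T:red}. Let $0<h\le1$, $|y|\le1$, and let $T$ be a positive integer. In scenarios {\rm(2)} and {\rm(3)}, extend $u$ oddly to $\R^d$ and put
\[
w_y(t,x)=e^{-iy\cdot\xi(t)}u(t,x+y)-u(t,x).
\]
Then, in the three scenarios respectively,
\begin{align}
\|u(\cdot+h)-u\|_{X([0,T])}&\lesssim1+hT^{1/2},\label{long1}\\
\|w_{he_d}\|_{L^2_tL^{\frac{2d}{d-2}}_x([0,T])}&\lesssim\|w_{he_d}\|_{L^\infty_tL^2_x}+hT,\label{long2}\\
\|w_y\|_{L^\infty_tL^2_x\cap L^2_tL^{\frac{2d}{d-2}}_x(J)}&\lesssim\inf_{t\in J}\|w_y(t)\|_2+|y|\int_JN(t)^3dt.\label{long3}
\end{align}
The Strichartz-type norm $X$ is defined in \eqref{X}. In \eqref{long3}, the parameters are normalized as in Subsection \ref{S:prop}, and $J\subset[0,\infty)$ is a finite union of consecutive intervals $I_k$ from that subsection.
\end{prop}

Compared with \cite{LMZ}, two further ingredients are needed for Theorem \ref{T:red}. The first is Proposition \ref{P:V2}, which places Dirichlet waves in the space $V^2$ of the \emph{free} flow. It allows us to transfer the inverse Strichartz theorem from $\R^d$. The second concerns reflected waves. In the energy-critical problem, Killip, Visan and Zhang \cite{KVZ5} identified the limiting geometries and showed by a Gaussian beam construction that reflected waves do not refocus. We do not follow reflected waves at all. Instead we use that $\R\times\Theta$ is convex in spacetime, in every Galilean frame. This forces a scattering bubble to emit some mass, forward or backward in time, that never meets the obstacle, and minimality forbids this. The restriction $d\ge3$ is needed mainly for the endpoint Strichartz estimate on $\R^d$.

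Section \ref{S:2} contains the geometry and the linear theory. Theorem \ref{T:red} is proved in Section \ref{S:3}, and Proposition \ref{P:long} in Section \ref{S:4}. Section \ref{S:5} excludes scenario (3) when $\int_0^\infty N^3dt<\infty$. Section \ref{S:6} excludes the remaining cases. The Appendix proves the boundary estimates behind Proposition \ref{P:V2}.

\section{Preliminaries}\label{S:2}
\subsection{Some notations and known estimates}
We write $\la f,g\ra=\int f\bar g$, $\tau_yf=f(\cdot+y)$, $x=(x',x_d)$, $2^*=\frac{2d}{d-2}$ and $2_*=\frac{2d}{d+2}$. The norm $\|\cdot\|_r$ is taken in $x$. Functions on a domain are extended by zero unless we say otherwise, and $n$ is the unit normal of $\Sigma$ pointing into $\Omega$. Constants may depend on $d$ and $\Theta$, and from Subsection \ref{S:prop} on they may depend on the minimal solution. For $a,b\in\mathbb C$, with $V=|a|^{4/d}+|b|^{4/d}$, we have $|F(a)-F(b)|\lesssim V|a-b|$ and
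\begin{equation}\label{point}
(|a|^{4/d}-|b|^{4/d})\Re(a\bar b)=\tfrac2{d+2}(|a|^p-|b|^p)+O(V|a-b|^2).
\end{equation}
To see \eqref{point}, write $2\Re(a\bar b)=|a|^2+|b|^2-|a-b|^2$ and use homogeneity and Taylor's formula at $|a|=|b|$.

A pair $(q,r)$ is admissible if $q\ge2$ and $\frac2q+\frac dr=\frac d2$. On $\R^d$ we use the Strichartz estimates for all admissible pairs \cite{KT}. Let $\mathcal S$ be a slab of width $\ell$ orthogonal to a unit vector $e$. The smoothing estimate of \cite{KPV} and the Christ--Kiselev lemma \cite{CK} give, for $t_0\in I$,
\begin{equation}\label{slab}
\|m(-ie\cdot\nabla)v\|_{L^2(I\times\mathcal S)}\lesssim\ell^{\frac12}\sup_s\frac{|m(s)|}{|s|^{1/2}}\Big(\|v(t_0)\|_2+\|(i\partial_t+\Delta)v\|_{L^{p'}_{t,x}(I)}\Big).
\end{equation}

Let $H^s_D$ be the Sobolev scale of $\Delta_\Omega$ and let $\chi\in C_c^\infty(\R^d)$. By \cite[Section 2]{BGT}, we have $\|\chi(\Delta_\Omega+\zeta)^{-1}\chi\|_{L^2\to L^2}\lesssim\la\zeta\ra^{-1/2}$ for $0<|\Im\zeta|\le1$ and, globally in time,
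\begin{equation}\label{LS}
\|\chi e^{it\Delta_\Omega}f\|_{L^2_tH_D^{1/2}}\lesssim\|f\|_2,\qquad
\Big\|\chi\int_0^te^{i(t-s)\Delta_\Omega}\chi G\,ds\Big\|_{L^2_tH_D^{1/2}}\lesssim\|G\|_{L^2_tH_D^{-1/2}} .
\end{equation}
By Kato's theory \cite{Ka}, the resolvent bound also gives
\begin{equation}\label{LSt}
\int\la\omega\ra^{1/2}\|\chi\tilde u(\omega)\|_2^2\,d\omega\lesssim\|f\|_2^2,\qquad\tilde u(\omega)=\int e^{it\omega}e^{it\Delta_\Omega}f\,dt.
\end{equation}
Since $d\ge3$, these estimates hold for the free flow as well.

\subsection{Model domains and their limits}
\begin{defn}[Symmetry group]
Let $\mathbf G$ consist of the affine maps
\[
g(t,x)=(t_0+\lambda^2t,\ x_0+2\lambda^2t\xi+\lambda Ox),\qquad\lambda>0,\ O\in O(d),
\]
and put $u^g(t,x)=\lambda^{d/2}e^{-i(\lambda\xi\cdot Ox+\lambda^2t|\xi|^2)}u(g(t,x))$. Let $\PP_\kappa=\{(t,x):x_d>-\kappa t^2\}$. A \emph{model domain} is a set $g^{-1}\V$, where $\V$ is one of
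\[
\R^{1+d},\qquad\PP_0,\qquad\PP_1,\qquad\R\times\Omega .
\]
We call these four \emph{types} Euclidean, flat, parabolic and exterior, and we order them from lowest to highest as listed.
\end{defn}

The complement of a model domain is closed and convex in $\R^{1+d}$. The map $u\mapsto u^g$ preserves $M$, $S$ and the equation. The substitution
\begin{equation}\label{AH}
u(t,x)\longmapsto e^{i(\kappa tx_d-\kappa^2t^3/3)}u(t,x-\kappa t^2e_d)
\end{equation}
of \cite{AH} turns the equation on $\PP_\kappa$ into \eqref{half}.

A \emph{test function} for a model domain $\U$ is the restriction to $\U$ of a function in $C_c^\infty(\R^{1+d})$ that vanishes on $\partial\U$. Its derivatives are computed in $\U$. We say that $u\in L^\infty_tL^2_x$, vanishing outside $\U$, is a \emph{weak solution} of $(i\partial_t+\Delta)u=G$ on an open interval $I$ if
\[
\iint u\,\overline{(i\partial_t+\Delta)\varphi}=\iint G\bar\varphi
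\]
for all test functions with time support in $I$. Smooth compactly supported functions that vanish on the boundary form a core for $\Delta_\Omega$, and for $\Delta+\kappa x_d$ on $\R^d_+$. In the second case this holds because $-\partial_z^2-\kappa z$ is limit point at infinity. Consequently the weak solutions with $G=0$ are exactly the functions $\Phi(t,s)f$, where $\Phi(t,s)$ is a unitary propagator between the $L^2$ spaces of the time slices of $\U$. Strong solutions on $\U$ are defined with $\Phi$ in place of $e^{i(t-s)\Delta_\Omega}$.

\begin{defn}\label{D:conv}
We write $\U_n\to\U$ on an open interval $I$ if the following hold.
\begin{enumerate}
\item[(i)] For every $t\in I$ and almost every $x$, the functions $1_{\U_n}$ and $1_\U$ are equal to the same constant on a fixed neighborhood of $(t,x)$ for large $n$.
\item[(ii)] Every test function $\varphi$ for $\U$ with time support in $I$ is the $L^p_{t,x}$ limit of test functions $\varphi_n$ for $\U_n$, with no larger time support, such that $(i\partial_t+\Delta)\varphi_n\to(i\partial_t+\Delta)\varphi$ in $L^2_{t,x}$.
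\end{enumerate}
\end{defn}

\begin{rem}\label{R:weak}
Let $\U_n\to\U$ on $I$. Let $u_n$ be weak solutions on $\U_n$, bounded in $C_tL^2_x$, whose forcing terms converge weakly in $L^{p'}_{t,x}$. By (ii), a weak limit $v$ of $u_n$ is a weak solution on $\U$. Moreover, with the weakly continuous representative of $v$,
\begin{equation}\label{ptw}
u_n(s_n)\rightharpoonup v(s)\ \text{ in }L^2\quad\text{whenever }s_n\to s\in I.
\end{equation}
Indeed, if $\psi\in C_c^\infty$ is supported in one of the neighborhoods from (i), then the equation shows that $\la u_n(t),\psi\ra$ is equicontinuous near $t=s$. Such functions $\psi$ span a dense subspace of $L^2$.
\end{rem}

\begin{lem}[Limits of domains]\label{L:geom}
Let $\U_n=g_n^{-1}\V$ be model domains of one type. Along a subsequence, their complements $\Gamma_n$ converge locally in the Hausdorff sense to a closed convex set $\Gamma$, possibly empty, and one of the following holds.
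\begin{enumerate}
\item[(E)] There is a closed interval $J^*$ such that $\U_n\to\R^{1+d}$ on each component of $\R\setminus J^*$. Either $J^*$ is empty, or $J^*$ is a point and $\Gamma\neq\emptyset$, or $\Gamma=J^*\times\R^d$.
\item[(N)] $\U_n\to\U=\R^{1+d}\setminus\Gamma$ on $\R$, where $\U$ is a non-Euclidean model domain whose type is not higher than that of $\V$. If the types agree, then $g_n=\sigma_nb_n$, where $\sigma_n\V=\V$ and $b_n$ converges in $\mathbf G$.
\end{enumerate}
Both $\PP_0$ and $\PP_1$ are limits of domains of exterior type.
\end{lem}

\begin{proof}
The set $\Gamma$ exists by Blaschke's selection theorem. Alternative (E) is clear if $\Gamma$ is empty, lies in a time slice, or has the form $J^*\times\R^d$. Otherwise there is $z^*\notin\Gamma$ whose displacement from the nearest point of $\Gamma$ has a nonzero spatial component. The points of $\Gamma_n$ nearest to $z^*$ converge, and so do the normals there. After a convergent sequence of translations, rotations and boosts, we may therefore assume that $0\in\partial\Gamma_n$ and that the outer normal of $\Gamma_n$ at $0$ is $(0,e_d)$.

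For the flat and parabolic types this means that $\U_n=\PP_{\kappa_n}$. If $\kappa_n\to\infty$, then $\Gamma\subset\{t=0\}$. Otherwise we may assume that $\kappa_n$ converges, and (N) holds. Here and below, when the boundaries converge in $C^\infty_{\rm loc}$, the functions $\varphi_n$ are obtained by composing $\varphi$ with diffeomorphisms that preserve $t$ and tend to the identity.

For the exterior type, $\Gamma_n=\{x+tv_n\in\rho_n\Theta_n\}$. Here $\Theta_n$ is congruent to $\Theta$ and has outer normal $e_d$ at $0$, and $v_n\perp e_d$. By strict convexity, $\Theta_n$ lies in a ball of fixed radius tangent to it at $0$. Hence
\[
|x+tv_n|^2\le C\rho_n|x_d|\qquad\text{on }\Gamma_n.
\]
If $|v_n|^2/(1+\rho_n)\to\infty$, this gives $\Gamma\subset\{t=0\}$. So assume that $|v_n|^2\lesssim1+\rho_n$.

\textbf{Case 1: $\rho_n\to\rho\in(0,\infty)$.} All parameters converge along a subsequence, and (N) holds with $\U$ of exterior type.

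\textbf{Case 2: $\rho_n\to\infty$.} Near $0$, $\partial\Theta_n$ is a graph $x_d=-f_n(x')$, where $f_n$ is uniformly smooth and vanishes to second order at $0$. On compact sets $\partial\Gamma_n$ is the graph $x_d=-\rho_nf_n((x'+tv_n)/\rho_n)$. It converges smoothly to $x_d=-\kappa t^2$, where $\kappa=\lim(2\rho_n)^{-1}\nabla^2f_n(0)(v_n,v_n)$. Thus (N) holds, and every $\kappa\ge0$ occurs.

\textbf{Case 3: $\rho_n\to0$.} Now $\Gamma$ is a line. Let $\psi_n(t,\cdot)$ be the capacitary potential of $\rho_n\Theta_n-tv_n$. Then $0\le\psi_n\le1$, $\psi_n\to0$ almost everywhere, and $\|\nabla\psi_n(t)\|_2^2=c\rho_n^{d-2}\to0$. For $\varphi_n=(1-\psi_n)\varphi$ we have
\[
(i\partial_t+\Delta)\varphi_n=(1-\psi_n)(i\partial_t+\Delta)\varphi-\nabla\psi_n\cdot(iv_n\varphi+2\nabla\varphi).
\]
So (E) holds with $J^*=\emptyset$.
\end{proof}

\subsection{Strichartz estimate, local well-posedness and stability}
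For $u:I\to L^2(\R^d)$ let
\[
\|u\|_{V^2(I)}^2=\sup_{t\in I}\|u(t)\|_2^2+\sup_{t_0<\dots<t_k}\sum_j\|e^{-it_j\Delta}u(t_j)-e^{-it_{j-1}\Delta}u(t_{j-1})\|_2^2,
\]
where $e^{it\Delta}$ is the free flow. If this norm is finite on $[0,\infty)$, then $e^{-it\Delta}u(t)$ converges as $t\to\infty$. The use of such spaces, and the argument of Lemma \ref{L:step} below, go back to \cite{KoT,HHK}.

\begin{prop}\label{P:V2}
On every model domain, $\|\Phi(\cdot,s)f\|_{V^2(\R)}\lesssim\|f\|_2$.
\end{prop}

The proof uses the operator
\[
\W=\big(|\omega+\Delta_\Sigma|+(1-\Delta_\Sigma)^{2/3}\big)^{1/2}
\]
on $L^2(\Sigma)$, which measures the normal frequency of a wave of energy $\omega$. The next lemma is proved in the Appendix. Trace estimates with weights of this kind were obtained by Tataru \cite{Ta} and Galkowski \cite{Ga}. We give a direct proof because we need both bounds with exactly dual weights.

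\begin{lem}\label{L:trace}
Let $\mathcal B$ be an open ball containing $\Theta$, and let $\omega\ge0$.
\begin{enumerate}
\item[(i)] If $(\Delta+\omega)\phi=0$ in $\mathcal B$, then $\|\W^{1/2}\phi\|_{L^2(\Sigma)}^2\lesssim\la\omega\ra^{1/2}\|\phi\|_{L^2(\mathcal B)}^2$.
\item[(ii)] If $(\Delta+\omega)\phi=0$ in $\mathcal B\cap\Omega$ and $\phi|_\Sigma=0$, then $\|\W^{-1/2}\partial_n\phi\|_{L^2(\Sigma)}^2\lesssim\la\omega\ra^{1/2}\|\phi\|_{L^2(\mathcal B\cap\Omega)}^2$.
\end{enumerate}
\end{lem}

\begin{proof}[\textbf{Proof of Proposition \ref{P:V2}}]
The norm is invariant under $\mathbf G$. It is also lower semicontinuous under weak convergence at each time. By Lemma \ref{L:geom} and Remark \ref{R:weak}, it is enough to treat $u=e^{it\Delta_\Omega}f$. We may assume that $f$ has compact spectral support.

Let $I_j=[t_{j-1},t_j)$ and $v_j=e^{it\Delta}f_j$, with $\hat f_j\in C_c^\infty$. Green's formula gives
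\begin{equation}\label{green}
\sum_j\la u(t),v_j(t)\ra\Big|_{t_{j-1}}^{t_j}=-i\int_\R\int_\Sigma\partial_nu\,\bar c,\qquad c=\sum_j1_{I_j}v_j|_\Sigma .
\end{equation}
Regard $\W$ as an operator on $L^2(\R\times\Sigma)$, with $\omega=i\partial_t$. By Lemma \ref{L:trace} and \eqref{LSt},
\begin{equation}\label{tr}
\|\W^{-1/2}\partial_nu\|_{L^2(\R\times\Sigma)}\lesssim\|f\|_2,\qquad\|\W^{1/2}v_j\|_{L^2(\R\times\Sigma)}\lesssim\|f_j\|_2 .
\end{equation}
On an eigenspace of $-\Delta_\Sigma$ with eigenvalue $\beta$ we have
\[
\|\W^{1/2}c\|^2\approx\|e^{i\beta t}c\|_{\dot H^{1/4}_t}^2+\la\beta\ra^{1/3}\|c\|_{L^2_t}^2.
\]
For functions $c_j$ of $t$, the Gagliardo formula and Hardy's inequality give
\[
\Big\|\sum_j1_{I_j}c_j\Big\|_{\dot H^{1/4}}^2\lesssim\sum_j\iint_{I_j^2}\frac{|c_j(t)-c_j(s)|^2}{|t-s|^{3/2}}+\sum_j\int_{I_j}\frac{|c_j(t)|^2}{\operatorname{dist}(t,\partial I_j)^{1/2}}\lesssim\sum_j\|c_j\|_{\dot H^{1/4}}^2 .
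\]
Therefore $\|\W^{1/2}c\|^2\lesssim\sum_j\|f_j\|_2^2$. By \eqref{tr}, the sum \eqref{green} is $O\big(\|f\|_2(\sum_j\|f_j\|_2^2)^{1/2}\big)$, and the proposition follows by duality.
\end{proof}

\begin{lem}\label{L:step}
Let $u\in C(I;L^2)$ and $\|u\|_{V^2}\le1$. For each $k\ge0$ there is a function $u_k$, equal to a free wave on each interval of a partition of $I$ into $O(4^k)$ intervals, such that
\[
\|u-u_k\|_{L^q_tL^r_x}\lesssim2^{-k(1-2/q)}
\]
for all admissible pairs with $2<q\le\infty$. In particular $\|u\|_{L^q_tL^r_x}\lesssim1$, and the set of all such $u$ is precompact in $L^2_{\rm loc}(I\times\R^d)$.
\end{lem}

\begin{proof}
Restart the free evolution each time $e^{-it\Delta}u(t)$ has moved by $2^{-k}$. Then $u_{k+1}-u_k$ consists of $O(4^k)$ free waves of size $O(2^{-k})$, so its $L^q_tL^r_x$ norm is $O(4^{k/q}2^{-k})$. Now sum in $k$. Precompactness follows from the case $q=\infty$, since the free flow is compact from $L^2$ to $L^2_{\rm loc}$ by local smoothing.
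\end{proof}

\begin{prop}[Strichartz estimates]\label{P:SZ}
Let $u$ be a weak solution of $(i\partial_t+\Delta)u=G$ on a model domain, with $G\in L^{p'}_{t,x}+L^1_tL^2_x$. Then $u$ is given by Duhamel's formula, and for admissible $(q,r)$ with $q>2$,
\[
\|u\|_{V^2}+\|u\|_{L^q_tL^r_x}\lesssim\|u(t_0)\|_2+\|G\|_{L^{p'}_{t,x}+L^1_tL^2_x}.
\]
\end{prop}

\begin{proof}
Weak solutions are unique, so it suffices to estimate the Duhamel formula. The data and the $L^1_tL^2_x$ part are covered by Proposition \ref{P:V2} and Lemma \ref{L:step}. Let $\|G\|_{L^{p'}_{t,x}}=1$. Divide time into $2^k$ intervals on which $G$ has norm $2^{-k/p'}$. On each of them, freeze the upper limit of the Duhamel integral at the left endpoint. By the dual Strichartz estimate, two successive approximations differ by $O(2^k)$ pieces of linear solutions, each of size $O(2^{-k/p'})$. The $V^2$ norm of this difference is $O(2^{k/2-k/p'})$, which is summable since $p'<2$.
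\end{proof}

Using the pair $(\frac{2(d+4)}d,\frac{2(d+4)}{d+2})$, we see that a solution of the nonlinear equation satisfies
\begin{equation}\label{Fend}
\|u\|_{V^2(I)}+\|F(u)\|_{L^2_tL^{2_*}_x(I)}\le C\big(M(u),S_I(u)\big).
\end{equation}
The usual contraction and iteration arguments \cite{Caz,TVZmin} use only the $L^p_{t,x}$ and $L^{p'}_{t,x}$ estimates. They give the following.

\begin{prop}[Local theory and stability]\label{P:stab}
On a model domain, every $L^2$ datum generates a unique maximal solution, and its mass is conserved. The solution blows up at any finite endpoint of its lifespan. If the mass is small, then $S_\R(u)\lesssim1$.

Given $L$, there are $\eps_0,C>0$, independent of the model domain, with the following property. If $v$ is a solution with $S_J(v)\le L$ and
\[
\eps:=\|\Phi(\cdot,t_0)(u_0-v(t_0))\|_{L^p_{t,x}(J)}\le\eps_0,
\]
then the solution with $u(t_0)=u_0$ exists on $J$. It satisfies $\|u-v\|_{L^p_{t,x}}\le C\eps$ and $\|u-v\|_{L^\infty_tL^2_x}\le\|u_0-v(t_0)\|_2+C\eps$.
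\end{prop}

\begin{lem}\label{L:limit}
Let $\U_n\to\U$ on $I$. Let $u_n$ be solutions on $\U_n$ of bounded mass, such that $S_J(u_n)$ is bounded for each compact $J\subset I$. Then a subsequence converges in $L^2_{\rm loc}$ to a solution $v$ on $\U$, and \eqref{ptw} holds.
\end{lem}

\begin{proof}
Convergence follows from \eqref{Fend} and Lemma \ref{L:step}. Hence $F(u_n)\rightharpoonup F(v)$ in $L^{p'}_{t,x}(J)$. Now apply Remark \ref{R:weak} and Proposition \ref{P:SZ}.
\end{proof}

\begin{lem}[Inverse Strichartz inequality]\label{L:inverse}
Let $u_n\in C(J_n;L^2)$ be bounded in $V^2(J_n)$, with $S_{J_n}(u_n)=1$. Then there are $g_n\in\mathbf G$ such that a subsequence of $(1_{J_n}u_n)^{g_n}$ has a nonzero weak limit in $L^p_{t,x}$.
\end{lem}

\begin{proof}
Suppose not, and let $H(z)=|z|^{p-2}z$. We use the decomposition of B\'egout and Vargas \cite[Theorem 5.4 and Lemma 5.5]{BV}. If $f_n$ is bounded in $L^2$, then along a subsequence
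\[
e^{it\Delta}f_n=\sum_{j\le k}(e^{it\Delta}\phi^j)^{g_n^j}+r_n^k,\qquad\lim_{k\to\infty}\limsup_{n\to\infty}\|r_n^k\|_{L^p_{t,x}}=0,
\]
and the product of two different terms of the sum tends to zero in $L^{p/2}_{t,x}$. Thus $H(e^{it\Delta}f_n)$ is approximated in $L^{p'}_{t,x}$ by $\sum_{j\le k}H((e^{it\Delta}\phi^j)^{g_n^j})$.

Let $I_n\subset J_n$ be intervals. In the frame of each profile, $1_{I_n}$ converges almost everywhere along a subsequence, while $1_{J_n}u_n$ converges weakly to zero. Hence $\int_{I_n}\la u_n,H(e^{it\Delta}f_n)\ra\,dt\to0$ along a subsequence.

By Lemma \ref{L:step} there are functions $v_n$, made of a bounded number of free waves, with $\|u_n-v_n\|_{L^p_{t,x}}\le\frac14$. Applying the last limit to each piece, we obtain
\[
\|v_n\|_{L^p_{t,x}}^p=\int_{J_n}\la v_n-u_n,H(v_n)\ra\,dt+o(1)\le\tfrac14\|v_n\|_{L^p_{t,x}}^{p-1}+o(1).
\]
This contradicts $\|v_n\|_{L^p_{t,x}}\ge\frac34$.
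\end{proof}

\subsection{Euclidean scattering cannot reverse the momentum}
For regular solutions the next lemma is immediate from the conservation of momentum. We need it in $L^2$.

\begin{lem}\label{L:mom}
Let $v$ be a solution on $\R^{1+d}$ with $S_\R(v)<\infty$, and let $v_\pm=\lim_{t\to\pm\infty}e^{-it\Delta}v(t)$. If $\hat v_+$ and $\hat v_-$ are supported on opposite sides of an affine hyperplane, then $v=0$.
\end{lem}

\begin{proof}
After a rotation and a boost, $\supp\hat v_\pm\subset\{\pm\eta_d\ge0\}$. For $0<h\le1$ put $\tau=\tau_{he_d}$, $w=\tau v-v$ and $V=|v|^{4/d}+|\tau v|^{4/d}$. Since the supports are essentially disjoint,
\[
\varrho(h)^2:=\|(\tau-1)v_+\|_2^2+\|(\tau-1)v_-\|_2^2=\|(\tau-1)(v_+-v_-)\|_2^2 .
\]
Strichartz estimates on finitely many intervals where $V$ is small in $L^{(d+2)/2}_{t,x}$ give $\|w\|_{L^p_{t,x}}\lesssim\varrho(h)$. For $\eps>0$ there is a spacetime ball $B$, independent of $h$, such that
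\[
\varrho(h)\lesssim\|Vw\|_{L^{p'}_{t,x}}\le\eps\|w\|_{L^p_{t,x}}+C_\eps\|w\|_{L^2(B)}.
\]
Taking $\eps$ small, we get $\varrho(h)\lesssim\|w\|_{L^2(B)}$. Since $v\in L^2_tH^{1/2}_{\rm loc}$, it follows that $\int_0^1h^{-2}\varrho(h)^2dh<\infty$. Therefore $\int|\eta_d||\hat v_\pm|^2<\infty$, and $\varrho(h)^2=o(h)$.

By the equation and \eqref{point},
\[
\frac d{dt}\Im\la\tau v,v\ra=-\mu\int(|\tau v|^{4/d}-|v|^{4/d})\Re(\tau v\,\bar v)\,dx=O\Big(\int V|w|^2dx\Big).
\]
Integration in time gives $\int\sin(h\eta_d)(|\hat v_+|^2-|\hat v_-|^2)\,d\eta=O(\varrho(h)^2)$. Dividing by $h$ and letting $h\to0$, we find $\int|\eta_d|(|\hat v_+|^2+|\hat v_-|^2)=0$.
\end{proof}

\section{Reduction to almost periodic solutions}\label{S:3}
Let $L(m)$ be the supremum of $S_I(u)$ over all solutions of mass at most $m$ on all model domains, and let
\[
M_c=\sup\{m:L(m)<\infty\}>0.
\]
If $M_c\ge M_*$, then Theorem \ref{T:main} and Corollary \ref{C:odd} follow from Propositions \ref{P:SZ} and \ref{P:stab}. From now on we assume that $M_c<M_*$. A solution on a model domain is called \emph{critical} if it has mass $M_c$ and blows up in both time directions. For a maximal solution, $S_J$ is computed over the part of $J$ in the lifespan.

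\subsection{The Palais--Smale condition}
We first record that a nearly minimal solution is almost orthogonal to every dispersed wave.

\begin{lem}\label{L:remove}
For every $\delta>0$ there is $\eps>0$ with the following property. Let $u_n$ be maximal solutions on model domains with $M(u_n)\to M_c$ and $S_{J_n}(u_n)\to\infty$, and let $s_n\in J_n$ lie in the lifespan. If $\|f_n\|_2\le1$ and $\|\Phi_n(\cdot,s_n)f_n\|_{L^p_{t,x}(J_n)}\le\eps$, then $\limsup|\la u_n(s_n),f_n\ra|\le\delta$.
\end{lem}

\begin{proof}
Suppose that $c_n=\la u_n(s_n),f_n\ra$ satisfies $|c_n|>\delta$ along a subsequence. Then $u_n(s_n)-c_nf_n$ has mass at most $M_c-\delta^2/2$ for large $n$. It generates a global solution with $S_\R\le L(M_c-\delta^2/2)$. If $\eps$ is small, Proposition \ref{P:stab} bounds $S_{J_n}(u_n)$, a contradiction.
\end{proof}

\begin{prop}\label{P:PS}
Let $u_n$ be maximal solutions on model domains $\U_n$. Suppose that
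\[
M(u_n)\to M_c,\qquad S_{(-\infty,t_n]}(u_n)\to\infty,\qquad S_{[t_n,\infty)}(u_n)\to\infty.
\]
Along a subsequence there are $g_n\in\mathbf G$, taking $\{t=0\}$ to $\{t=t_n\}$, such that $g_n^{-1}\U_n$ satisfies alternative {\rm(N)} and $u_n^{g_n}(0)$ converges in $L^2$. The limit generates a critical solution on the limiting domain.
\end{prop}

\begin{proof}
Choose $J_n=[t_n,t_n']$ with $S_{J_n}(u_n)=1$. Apply the symmetries from Lemma \ref{L:inverse}, without changing notation, so that $1_{J_n}u_n\rightharpoonup Z\neq0$. We may assume that the endpoints of $J_n$ converge in $[-\infty,\infty]$ and that Lemma \ref{L:geom} applies. In case (N) put $J^*=\emptyset$.

The function $Z$ vanishes almost everywhere on $\Gamma$. After a fixed time translation we may thus assume that $0\notin J^*$, that $0$ is interior to $\lim J_n$, and that $Z$ does not vanish on any time interval around $0$. Let $I^*$ be the component of $\R\setminus J^*$ that contains $0$. It is unbounded on at least one side.

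By Helly's theorem, we may assume that the scattering size of $u_n$ between $0$ and $t$ converges in $[0,\infty]$ for every $t$. Let $I\ni0$ be the interior of the set of $t\in I^*$ for which the limit is finite. Lemma \ref{L:limit} gives a limiting solution $v$ on $I$, with $0<M(v)\le M_c$. The next two claims have evident backward versions.

\begin{claim}\label{C:1}
If $T=\sup I$ belongs to $I^*$, then $S_{[0,T)}(v)=\infty$.
\end{claim}

If not, $v$ extends to $T$ and $v(T)\ne0$. Choose $\psi\in C_c^\infty$ with $\|\psi\|_2=1$ and $\la v(T),\psi\ra\neq0$, supported in a neighborhood as in Definition \ref{D:conv}(i). For small $r$ and large $n$ we have $[T-r,T+r]\times\supp\psi\subset\U_n$. On this time interval $\psi$ solves the linear equation with forcing $\Delta\psi$. So $\Phi_n(\cdot,T-r)\psi$ has $L^p_{t,x}$ norm $O(r^{1/p})$ there. On the other hand, $S_{[T-r,T+r]}(u_n)\to\infty$. Lemma \ref{L:remove} gives $\la v(T-r),\psi\ra\to0$ as $r\to0$. This contradiction proves the claim.

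Call $\eta\in\R^d$ \emph{escaping} if there are $r,T>0$ such that
\[
\{(t,x):t\ge T,\ |x/t-2\eta|<r\}\subset\U_n\qquad\text{for all large }n.
\]

\begin{claim}\label{C:2}
Suppose that $\sup I=\infty$ and $S_{[0,\infty)}(v)<\infty$, so that $v_+=\lim_{t\to\infty}e^{-it\Delta}v(t)$ exists by \eqref{Fend}. Then $\hat v_+$ vanishes near every escaping $\eta$.
\end{claim}

Let $\|\psi\|_2=1$, with $\hat\psi\in C_c^\infty(B(\eta,r/4))$. Take $\zeta\in C_c^\infty(B(2\eta,r))$ with $0\le\zeta\le1$ and $\zeta=1$ on $B(2\eta,3r/4)$. By nonstationary phase, $f(t)=\zeta(x/t)e^{it\Delta}\psi$ satisfies
\[
\|f(t)-e^{it\Delta}\psi\|_2+\|(i\partial_t+\Delta)f(t)\|_2\lesssim t^{-2}.
\]
For $t\ge T$ it is supported in $\U_n$. Hence $\|\Phi_n(\cdot,s)f(s)\|_{L^p_{t,x}([s,\infty))}\to0$ as $s\to\infty$, uniformly for large $n$. Since $S_{[s,\infty)}(u_n)\to\infty$ for each $s$, Lemma \ref{L:remove} gives $\la v(s),f(s)\ra\to0$. Thus $\la v_+,\psi\ra=0$, and the claim follows.

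\textbf{Case 1: $\Gamma=\emptyset$.} Here $I^*=\R$ and $v$ is Euclidean. By Theorem \ref{T:Dodson} and Claim \ref{C:1}, $I=\R$ and $S_\R(v)<\infty$. Since $0\notin\Gamma_n$ for large $n$, convexity gives unit vectors $(\alpha_n,\beta_n)$ with $\Gamma_n\subset\{\alpha_nt+\beta_n\cdot x<0\}$. We may assume that they converge to $(\alpha,\beta)$. Every $\eta$ with $\alpha+2\beta\cdot\eta>0$ is escaping, and every $\eta$ with $\alpha+2\beta\cdot\eta<0$ is escaping backward in time. By Claim \ref{C:2},
\[
\supp\hat v_\pm\subset\{\pm(\alpha+2\beta\cdot\eta)\le0\}.
\]
If $\beta=0$, one of $v_\pm$ is zero. If $\beta\ne0$, Lemma \ref{L:mom} applies. Either way $v=0$, so this case does not occur.

\textbf{Case 2: $\Gamma\ne\emptyset$.} Fix $z\in\Gamma$ and $z_n\in\Gamma_n$ with $z_n\to z$. Consider the closed convex set
\[
\mathcal R=\{\eta:\ z+s(1,2\eta)\in\Gamma\text{ for all }s\ge0\}.
\]
Every $\eta\notin\mathcal R$ is escaping. Indeed, if $\eta$ is not escaping, there are $n_j\to\infty$ and $(s_j,y_j)\in\Gamma_{n_j}$ with $s_j\to\infty$ and $y_j/s_j\to2\eta$. The segments from $z_{n_j}$ to $(s_j,y_j)$ lie in $\Gamma_{n_j}$ and converge to the ray in the definition of $\mathcal R$.

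Suppose that $I^*$ is unbounded above and that $v$ does not blow up forward. By Claims \ref{C:1} and \ref{C:2}, $\hat v_+=0$ outside $\mathcal R$. But $v$ vanishes on $\Gamma$, and $|e^{it\Delta}v_+|-(2t)^{-d/2}|\hat v_+(\cdot/2t)|\to0$ in $L^2$. So $\hat v_+=0$ in the interior of $\mathcal R$ as well. As $\partial\mathcal R$ is a null set, $v=0$, a contradiction.

Thus $v$ blows up in each direction in which $I^*$ is unbounded. Theorem \ref{T:Dodson} now excludes alternative (E). Hence (N) holds, $I^*=\R$, and $v$ blows up in both directions. It follows that $M(v)=M_c$, so $v$ is critical.

In the present frame $t_n\le0$ and $S_{[t_n,0]}(u_n)\le1$. Since $v$ blows up backward, a subsequence of $t_n$ converges to some $s\in I$. Then $u_n(t_n)\rightharpoonup v(s)$ by \eqref{ptw}. The convergence is strong because the masses converge. A time translation by $t_n$ completes the proof.
\end{proof}

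\begin{proof}[\textbf{Proof of Theorem \ref{T:red}}]
By the definition of $M_c$ there is a sequence as in Proposition \ref{P:PS}, so critical solutions exist. Let $\V\in\{\PP_0,\PP_1,\R\times\Omega\}$ have the lowest type that carries one, and let $u$ be any critical solution on $\V$.

Given times $t_n$, apply Proposition \ref{P:PS} with $u_n=u$. By the choice of $\V$, the limiting domain has the same type. So $g_n=\sigma_nb_n$ as in Lemma \ref{L:geom}, and the orbit of $u$ is precompact modulo the stabilizer of $\V$. Up to a compact group, the stabilizers are as follows.
\begin{itemize}
\item For $\R\times\Omega$: the time translations.
\item For $\PP_1$: the translations and boosts orthogonal to $e_d$, and the maps $(t,x)\mapsto(t+t_0,x-(t_0^2+2t_0t)e_d)$. The latter become time translations under \eqref{AH}.
\item For $\PP_0$: the time translations, the dilations, and the translations and boosts orthogonal to $e_d$.
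\end{itemize}
Choosing a representative at each time, as in \cite{TVZmin}, we obtain the compactness asserted in (1)--(3). In the first two cases there is no dilation, so the local existence time is uniform and $u$ is global. The bound on $N(t)$ in the flat case is arranged in the next subsection.
\end{proof}

\subsection{The properties of the almost periodic solution}\label{S:prop}
Let $u$ be a critical solution on $\PP_0$. Put $L_0=1+L_{\R^d}(M_c)$. Divide the lifespan into intervals $I_k=[t_k,t_{k+1})$, $k\in\mathbb Z$, with $t_0=0$ and $S_{I_k}(u)=L_0$. Let
\[
N_k=|I_k|^{-1/2},\qquad\xi_k=\xi(t_k).
\]
Let $u^{(k)}=u^g$, where $g$ has parameters $(t_k,x(t_k),\xi_k)$, $\lambda=1/N_k$ and $O=\mathrm{Id}$.

\begin{lem}\label{L:const}
The set $\{u^{(k)}\}$ is precompact in $C_tL^2_x\cap L^p_{t,x}([0,1])$, and $|\xi_{k+1}-\xi_k|\lesssim N_k$.
\end{lem}

\begin{proof}
By Proposition \ref{P:stab}, every element of the closure of \eqref{ap} generates a critical solution. The time at which its scattering size reaches $L_0$ is a positive continuous function on this compact set. Hence $N_k\approx N(t_k)$, and precompactness follows from Proposition \ref{P:stab}. The functions $u^{(k)}(1)$ and $u^{(k+1)}(0)$ lie in a compact subset of $L^2\setminus\{0\}$. They differ by a phase, a dilation, a translation and a modulation, whose parameters must therefore be bounded.
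\end{proof}

If $\sup_{k\ge0}N_k=\infty$, choose $k_j\to\infty$ with $N_{k_j}=\max_{0\le k\le k_j}N_k$. A subsequence of $u^{(k_j)}(0)$ converges to the datum of a critical solution. By Proposition \ref{P:stab}, all its intervals $I_k$ with $k<0$ have length at least $1$. We replace $u$ by the time reversal of this solution. Thus, after a dilation, we may always assume that $N_k\le1$ for $k\ge0$. In particular $u$ is defined on $[0,\infty)$.

By Lemma \ref{L:const} we may redefine
\[
N(t)=N_k,\qquad\xi(t)=\xi_k,\qquad x(t)=x(t_k)+2(t-t_k)\xi_k\qquad(t\in I_k).
\]
Then $\int_{I_k}N^3dt=N_k$. This finishes the proof of Theorem \ref{T:red}.

In scenarios (2) and (3) we now extend $u$ oddly in $x_d$. It solves
\begin{equation}\label{odd}
i\partial_tu+\Delta u+\kappa|x_d|u=F(u)\qquad\text{on }\R^d.
\end{equation}
Compactness has two consequences. First,
\begin{equation}\label{equi}
\|w_y(t)\|_2\le\varpi(|y|N(t)),\qquad\text{where }\varpi(s)\downarrow0\text{ as }s\downarrow0.
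\end{equation}
Second, for every $\eps>0$ there is $R$ such that, for $t\ge0$ and $|y|\le1$,
\begin{equation}\label{split}
|u|^{4/d}+|\tau_yu|^{4/d}\le V_1+RN(t)^21_{B(t)},\qquad\|V_1(t)\|_{d/2}\le\eps,
\end{equation}
where $B(t)=\{|x-x(t)|\le R/N(t)\}$.

In scenario (1), let $\mathcal K$ be the closure of the orbit. It is compact and invariant under the flow. So the solutions $v$ with $v(0)\in\mathcal K$, restricted to $[0,1]$, form a compact subset of $L^p_{t,x}\setminus\{0\}$.

\section{Long time Strichartz estimate}\label{S:4}
In each scenario the increment solves a linear equation with a potential of size $|u|^{4/d}$. The small part of the potential is absorbed by the endpoint Strichartz estimate. The localized part is handled by local smoothing.

\subsection{The flat wall}
\begin{proof}[\textbf{Proof of \eqref{long3}}]
Write $w=w_y$, $h=|y|$, $e=y/h$ and $K=\int_JN^3dt$. Let $A<\infty$ be the left side of \eqref{long3}. On each $I_k$,
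\[
(i\partial_t+\Delta)w=G,\qquad|G|\lesssim(|u|^{4/d}+|\tau_yu|^{4/d})|w|.
\]
At $t_{k+1}$ the function $w$ jumps by $O(hN_k)$ in $L^2$, by Lemma \ref{L:const}. The Strichartz estimates, \eqref{split} and H\"older's inequality give
\begin{equation}\label{A1}
A\lesssim\inf_J\|w(t)\|_2+hK+\eps A+C_\eps\Big(\sum_kN_k^2\int_{I_k}\int_{B(t)}|w|^2\Big)^{1/2}.
\end{equation}

Fix $k$ and boost so that $\xi_k=0$. Then $B(t)$ is a fixed ball and $w=(\tau_y-1)u$. For $\Lambda>0$, let $\Pi$ be the Fourier projection onto $\{|e\cdot\eta|\le\Lambda\}$. On $I_k$ we have $\|G\|_{L^{p'}_{t,x}}\lesssim A$ and $\|F(u)\|_{L^{p'}_{t,x}}\lesssim1$. We estimate $(1-\Pi)w$ by applying \eqref{slab} to $w$ with $m=1_{|s|>\Lambda}$. We estimate $\Pi w$ by applying it to $u$ with $m=(e^{ihs}-1)1_{|s|\le\Lambda}$. This gives
\[
\int_{I_k}\int_{B(t)}|w|^2\lesssim\frac R{N_k}\big(\Lambda^{-1}A^2+\Lambda h^2\big).
\]
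The last term of \eqref{A1} is therefore at most $C'_\eps(K\Lambda^{-1}A^2+K\Lambda h^2)^{1/2}$. Choose $\eps$ small, and then take $\Lambda$ to be a large multiple of $K$. The terms containing $A$ are absorbed, and \eqref{long3} follows.
\end{proof}

\subsection{The accelerating wall}
In the other two scenarios we need local smoothing with an endpoint forcing term. Estimates of this type are due to Ionescu and Kenig \cite{IK}. We obtain the ones we need from a positive commutator.

Let $A_\nu$ be the Weyl quantization on $\R^\nu$ of $x\cdot\xi/(\la x\ra\la\xi\ra)$. It is self-adjoint and bounded on $L^r$ for $1<r<\infty$. The Weyl symbol of $i[-\Delta,A_\nu]$ is
\[
2\la x\ra^{-3}\la\xi\ra^{-1}\Big(|\xi|^2+\sum_{j<k}(x_j\xi_k-x_k\xi_j)^2\Big).
\]
This is a sum of squares of real symbols of size $\la x\ra^{-1/2}\la\xi\ra^{1/2}$. Replacing the quantization of each square by the square of the quantization produces an error with symbol of size $\la x\ra^{-3}\la\xi\ra^{-1}$; see \cite[Chapter 18]{Ho}. Hence
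\begin{equation}\label{comm}
\la i[-\Delta,A_\nu]f,f\ra\ge\|\la x\ra^{-3/2}f\|_{H^{1/2}}^2-C\|\la x\ra^{-3/2}f\|_2^2 .
\end{equation}
We combine this with the identity
\begin{equation}\label{heis}
\frac d{dt}\la Aw,w\ra=\la i[H,A]w,w\ra+2\Im\la G,Aw\ra\qquad\text{when }i\partial_tw=Hw+G.
\end{equation}

Write $z=x_d$, $D=-i\partial_z$ and $\|w\|_Y=\|\la D\ra^{1/2}\la z\ra^{-3/2}w\|_{L^2_{t,x}}$. By interpolation, for every $\delta>0$,
\begin{equation}\label{interp}
\|\la z\ra^{-3/2}w\|_{L^2_{t,x}}\le\delta\|w\|_Y+C_\delta\|\la D\ra^{-3/2}w\|_{L^2_{t,x}}.
\end{equation}

\begin{lem}\label{L:stark}
Let $w\in C([0,T];L^2(\R^d))$ solve $(i\partial_t+\Delta+|z|)w=G_1+G_2$. Then, uniformly in $T$,
\[
\|w\|_{L^2_tL^{2^*}_x}+\|w\|_Y\lesssim\mathcal N:=\|w\|_{L^\infty_tL^2_x}+\|G_1\|_{L^2_tL^{2_*}_x}+\|G_2\|_{L^1_tL^2_x}+\|\la D\ra^{-3/2}w\|_{L^2_{t,x}}.
\]
\end{lem}

\begin{proof}
The commutator of $|z|$ with a spatial mollifier tends to zero in norm on $L^2$. So we may assume that $w\in C_tH^\infty_x$, and then the left side is finite.

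Let $W\in\{z,-z,|z|\}$ and $H=-\Delta-W$, and let $A_1$ act in the variable $z$. Write $W=W_1+W_2$, where $W_1'\in C_b^\infty$ and $W_2$ is bounded with compact support. The operator $[W_1,A_1]$ has order $-3$, and $|\la W_2f,A_1f\ra|\lesssim\|\la z\ra^{-3/2}f\|_2^2$. Thus \eqref{comm} and \eqref{interp} imply
\begin{equation}\label{comm2}
\int\la i[H,A_1]f,f\ra\,dt\ge\tfrac12\|f\|_Y^2-C\|\la D\ra^{-3/2}f\|_{L^2_{t,x}}^2 .
\end{equation}
For $W=|z|$, this and \eqref{heis} give
\begin{equation}\label{Y}
\|w\|_Y^2\lesssim\mathcal N^2+\mathcal N\|w\|_{L^2_tL^{2^*}_x}.
\end{equation}

For $W=\pm z$, the endpoint Strichartz estimates hold by \eqref{AH}. Also $i[H,\pm D\la D\ra^{-1}]=\la D\ra^{-3}$. Adding a large multiple of $\pm D\la D\ra^{-1}$ to $A_1$ therefore removes the last term of \eqref{comm2}. So the solution of $(i\partial_t+\Delta\pm z)\varphi=\Psi$, $\varphi(T)=0$, satisfies
\begin{equation}\label{dualY}
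\|\varphi\|_{L^\infty_tL^2_x\cap L^2_tL^{2^*}_x}+\|\varphi\|_Y\lesssim\|\Psi\|_{L^2_tL^{2_*}_x}.
\end{equation}
Take a smooth partition $\chi_+(z)+\chi_-(z)=1$ with $\chi_\pm=0$ for $\pm z\le-1$. Then
\[
(i\partial_t+\Delta\pm z)(\chi_\pm w)=\chi_\pm(G_1+G_2)+2\chi_\pm'\partial_zw+\big(\chi_\pm''+\chi_\pm(\pm z-|z|)\big)w .
\]
The last two terms are supported in $|z|\le1$. Pairing with $\varphi$ and using \eqref{dualY}, we obtain $\|w\|_{L^2_tL^{2^*}_x}\lesssim\mathcal N+\|w\|_Y$. Together with \eqref{Y}, this proves the lemma.
\end{proof}

\begin{proof}[\textbf{Proof of \eqref{long2}}]
Since $\xi(t)\perp e_d$, we have $w:=w_{he_d}=\tau u-u$, where $\tau=\tau_{he_d}$. Lemma \ref{L:stark} applies with
\[
G_1=F(\tau u)-F(u),\qquad G_2=(|z|-|z+h|)\tau u.
\]
The norm of $G_1$ is finite by \eqref{Fend}. Moreover, $\|G_2\|_{L^1_tL^2_x}\lesssim hT$ and $\|\la D\ra^{-3/2}w\|_{L^2_{t,x}}\lesssim hT^{1/2}$. Since $x(t)\perp e_d$, \eqref{split} gives
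\[
\|G_1\|_{L^2_tL^{2_*}_x}\lesssim\eps\|w\|_{L^2_tL^{2^*}_x}+C_\eps\|\la z\ra^{-3/2}w\|_{L^2_{t,x}}.
\]
Now use \eqref{interp}, choosing first $\eps$ and then $\delta$ small.
\end{proof}

\subsection{The obstacle}
Fix $\chi\in C_c^\infty(\R^d)$ with $0\le\chi\le1$ and $\chi=1$ near $\Theta$. For an interval $J$ with integer endpoints let
\begin{equation}\label{X}
\|w\|_{X(J)}^2=\sum_{[k,k+1]\subset J}\|\chi w\|_{L^p_{t,x}([k,k+1])}^2+\|(1-\chi)w\|_{L^2_tL^{2^*}_x(J)}^2 .
\end{equation}
Define $X'$ in the same way, with $p'$ and $2_*$ in place of $p$ and $2^*$. The proof of the next lemma is a gluing argument in the spirit of \cite{ST,Iv}.

\begin{lem}\label{L:ext}
If $(i\partial_t+\Delta_\Omega)w=G$ on $[0,T]$ and $\chi_1\in C_c^\infty(\R^d)$, then, uniformly in $T$,
\[
\|w\|_X\lesssim\|w(0)\|_2+\|G\|_{X'},\qquad\|\chi_1w\|_{L^2_tH_D^{1/2}}\lesssim_{\chi_1}\|w(0)\|_2+\|G\|_{X'}.
\]
\end{lem}

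\begin{proof}
Apply \eqref{comm} and \eqref{heis} on $\R^d$ with $A_d$, and note that $\|\la x\ra^{-3/2}f\|_2\lesssim\|f\|_{2^*}$. This shows that the free Duhamel operator maps $L^2_tL^{2_*}_x$ to $L^2_tH^{1/2}_{\rm loc}$. By duality, it maps spatially localized elements of $L^2_tH^{-1/2}$ to $L^2_tL^{2^*}_x$. The Dirichlet Duhamel operator maps localized elements of $L^2_tH_D^{-1/2}$ to $L^p_{t,x}$, by \eqref{LS}, Proposition \ref{P:SZ} and \cite{CK}.

Let $\tilde\chi\in C_c^\infty$ equal $1$ near $\supp\chi$. The function $(1-\chi)w$ solves the free equation with forcing $(1-\chi)G-[\Delta,\chi]w$. Hence
\begin{equation}\label{far}
\|(1-\chi)w\|_{L^2_tL^{2^*}_x}\lesssim\|w(0)\|_2+\|\tilde\chi w\|_{L^2_tH_D^{1/2}}+\|(1-\chi)G\|_{L^2_tL^{2_*}_x}.
\end{equation}
On $[k,k+1]$, apply Duhamel's formula to $\chi w$, starting from a time where $\|\chi w(t)\|_2$ is smallest. With all norms taken on this interval,
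\begin{equation}\label{near}
\|\chi w\|_{L^p_{t,x}}\lesssim\|\tilde\chi w\|_{L^2_tH_D^{1/2}}+\|\chi G\|_{L^{p'}_{t,x}}.
\end{equation}
Both bounds hold for every such $\chi$. If $G$ is supported in a fixed ball, they also hold with $G$ measured in $L^2_tH_D^{-1/2}$.

For such $G$, \eqref{LS} controls $\tilde\chi w$. So the Duhamel operator maps localized elements of $L^2_tH_D^{-1/2}$ into $\ell^2_kL^p_{t,x}$ on $\supp\chi$, and into $L^2_tL^{2^*}_x$ on $\supp(1-\chi)$. The dual of this statement, after time reversal, together with \eqref{LS} for the data, is the second estimate of the lemma. Inserting it in \eqref{far} and \eqref{near} gives the first.
\end{proof}

\begin{proof}[\textbf{Proof of \eqref{long1}}]
Let $w=u(\cdot+h)-u$ and $G=F(u(\cdot+h))-F(u)$. By \eqref{Fend}, $\|G\|_{X'}<\infty$. Split $|u|^{4/d}$ into a bounded part with compact support and a small part. The latter is measured in $L^{(d+2)/2}_{t,x}$ on unit intervals for $\chi G$, and in $L^\infty_tL^{d/2}_x$ for $(1-\chi)G$. By compactness, for every $\eps>0$ there is a ball $B$ such that
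\[
\|G\|_{X'}\le\eps\|w\|_X+C_\eps\|w\|_{L^2([0,T]\times B)}.
\]
Fix $\eps$ small and take $\chi_1=1$ near $\bar B$. Lemma \ref{L:ext} gives
\[
\|w\|_X+\|\chi_1w\|_{L^2_tH_D^{1/2}}\lesssim1+\|w\|_{L^2([0,T]\times B)} .
\]
By Rellich's theorem, $\|w\|_{L^2(B)}\le\delta\|\chi_1w\|_{H_D^{1/2}}+C_\delta\|w\|_{H^{-2}(\Omega)}$. By the equation and \eqref{Fend}, $\partial_tu$ is bounded in $L^2_tH^{-2}(\Omega)$ on unit intervals. Hence $\|w\|_{L^2_tH^{-2}}\lesssim hT^{1/2}$. Taking $\delta$ small proves \eqref{long1}.
\end{proof}

\section{Rapid cascade}\label{S:5}
\begin{thm}\label{T:cascade}
Scenario {\rm(3)} cannot occur with $\int_0^\infty N(t)^3dt<\infty$.
\end{thm}

\begin{proof}
Let $K_j=\sum_{k\ge j}N_k$, so that $K_j\to0$. Since $N_k\to0$, \eqref{equi} shows that $\|w_y(t)\|_2\to0$ as $t\to\infty$. Apply \eqref{long3} on $[t_j,t_k)$ and let $k\to\infty$. We get $\|w_y(t_j)\|_2\lesssim|y|K_j$ for $|y|\le1$. Therefore $u(t_j)\in H^1(\R^d)$ and
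\[
\|(\nabla-i\xi_j)u(t_j)\|_2\lesssim K_j .
\]
By Lemma \ref{L:const}, $\xi_j$ converges to some $\xi_\infty\perp e_d$, and $|\xi_j-\xi_\infty|\lesssim K_j$. After a boost, which preserves oddness, $\xi_\infty=0$. Then $\|\nabla u(t_j)\|_2\to0$.

On $\R^d$, $H^1$ regularity persists and the energy
\[
E(u)=\tfrac12\|\nabla u\|_2^2+\tfrac{\mu d}{2(d+2)}\|u\|_p^p
\]
is conserved \cite{Caz}. Hence $E(u)=0$. The function $f=1_{x_d>0}u(0)$ belongs to $H^1(\R^d)$, has mass $M_c<M_*$, and satisfies $E(f)=\frac12E(u)=0$. By \eqref{GN}, $f=0$, a contradiction.
\end{proof}

\section{Quasi-soliton}\label{S:6}
\subsection{The two walls}
A wall can only push the solution away from itself. We measure this with a finite difference version of the normal momentum. For the flat wall we first show that the push is bounded below.

\begin{lem}\label{L:push}
In scenario {\rm(3)} there is $c>0$ such that
\[
\int_{I_k}\int_{0<x_d<h}|u|^2\,dx\,dt\ge ch^3N_k\qquad(k\ge0,\ 0<h\le c).
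\]
\end{lem}

\begin{proof}
By scaling, and since $N_k\le1$, it suffices to prove $\int_0^1\int_{0<x_d<h}|u^{(k)}|^2\ge ch^3$ for $h\le c$. Suppose that this fails. Then there are $h_n\to0$ and $k_n$ such that the $L^2_{t,x}$ norm of $u^{(k_n)}$ on the layer $0<x_d<h_n$ is $o(h_n^{3/2})$. By Lemma \ref{L:const} we may assume that $u^{(k_n)}\to v$ in $C_tL^2_x\cap L^p_{t,x}$.

Let $\varphi\in C_c^\infty((0,1)\times\R^d)$. Let $\theta$ be smooth, with $\theta=0$ on $(-\infty,0]$ and $\theta=1$ on $[1,\infty)$. Test the equation against $\theta(x_d/h_n)\varphi$. The function $[\Delta,\theta(x_d/h_n)]\varphi$ is supported in the layer and has $L^2_{t,x}$ norm $O(h_n^{-3/2})$, so its contribution tends to zero. Thus $1_{x_d>0}v$ solves the equation on all of $\R^d$. It has mass $M_c$ and scattering size $L_0>L_{\R^d}(M_c)$. This contradicts Theorem \ref{T:Dodson}.
\end{proof}

\begin{thm}\label{T:wall}
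Scenario {\rm(2)} cannot occur. Scenario {\rm(3)} cannot occur with $\int_0^\infty N(t)^3dt=\infty$.
\end{thm}

\begin{proof}
For $s>0$ write $u_\pm=u(t,x\pm se_d)$. Define the Morawetz action
\[
\MM(t)=\frac1{h^2}\int_0^h(h-s)\Im\int_{x_d>0}u_+\bar u_-\,dx\,ds .
\]
By \eqref{equi}, $\sup_{t\ge0}|\MM(t)|=o(1)$ as $h\to0$. Since $u$ is odd,
\[
\int_{x_d>0}(\bar u_-\Delta u_+-u_+\Delta\bar u_-)\,dx=\partial_s\int_{\R^{d-1}}|u(t,x',s)|^2dx' .
\]
Using \eqref{odd} and integrating by parts in $s$, we find
\begin{align}
\MM'(t)&=\frac1{h^2}\int_{0<x_d<h}|u|^2dx\label{M1}\\
&\quad+\frac{2\kappa}{h^2}\int_0^h(h-s)\int_{x_d>0}\min(x_d,s)\Re(u_+\bar u_-)\,dx\,ds\label{M2}\\
&\quad-\frac\mu{h^2}\int_0^h(h-s)\int_{x_d>0}(|u_+|^{4/d}-|u_-|^{4/d})\Re(u_+\bar u_-)\,dx\,ds.\label{M3}
\end{align}
To justify this, mollify \eqref{odd} with an even kernel. After integration in time, every term passes to the limit because $u\in C_tL^2_x\cap L^p_{t,x}$.

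Let $J=[0,T)$, where $T$ is an integer if $\kappa=1$ and $T=t_k$ if $\kappa=0$. Put $K=\int_JN^3dt$, which tends to infinity with $T$. Fix $\delta>0$ and take $h=\delta/K$.

The term \eqref{M1} is nonnegative. If $\kappa=0$, its integral over $J$ is at least $chK$, by Lemma \ref{L:push}. If $\kappa=1$, compactness shows that \eqref{M2} equals $\frac h3(M_c+o(1))$, uniformly in $t$. In both cases, for large $T$,
\[
\int_J\big(\eqref{M1}+\eqref{M2}\big)\,dt\ge c\delta,
\]
with $c>0$ independent of $\delta$.

By \eqref{point}, the spatial integral in \eqref{M3} is bounded by a constant times
\[
\int_{|x_d|<h}|u|^p\,dx+\|u\|_2^{4/d}\|w_{2se_d}\|_{2^*}^2 .
\]
Oddness gives $2|u(x',a)|\le|u(x',a)-u(x',b)|+|u(x',a)-u(x',-b)|$. Averaging over $0<b<h$, we obtain
\[
\int_{|x_d|<h}|u|^p\,dx\lesssim\frac1h\int_0^{2h}\|w_{se_d}\|_p^p\,ds\lesssim\frac1h\int_0^{2h}\|w_{se_d}\|_{2^*}^2\,ds .
\]
Therefore \eqref{long2}, \eqref{long3} and \eqref{equi} give
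\[
\int_J|\eqref{M3}|\,dt\lesssim\sup_{0<s\le2h}\|w_{se_d}\|_{L^2_tL^{2^*}_x(J)}^2\lesssim o(1)+\delta^2 .
\]
Integrating $\MM'$ over $J$ and letting $T\to\infty$, we conclude that $c\delta\le C\delta^2$. This is false for small $\delta$.
\end{proof}

\subsection{The obstacle}
Here \eqref{long1} produces solutions that are regular enough for the classical virial identity.

\begin{lem}\label{L:reg}
In scenario {\rm(1)}, for every positive integer $\ell$ there is a solution $v$ with values in $\mathcal K$ such that $\|\partial_tv\|_{X([0,\ell])}^2\lesssim\ell$. It belongs to $L^2([0,\ell];H^2_{\rm loc}(\bar\Omega))$. For large $\rho$, uniformly in $\ell$,
\begin{equation}\label{en}
\int_0^\ell\int_{|x|<2\rho}|\nabla v|^2\lesssim_\rho\ell,\qquad\frac1\rho\int_0^\ell\int_{\rho<|x|<2\rho}|\nabla v|^2=o_\rho(1)\,\ell .
\end{equation}
\end{lem}

\begin{proof}
Let $h_n\to0$, and apply \eqref{long1} with $T\ge h_n^{-2}$ a multiple of $\ell$. By the pigeonhole principle there are integers $s_n$ such that
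\[
\|u(\cdot+h_n)-u\|_{X([s_n,s_n+\ell])}^2\lesssim h_n^2\ell.
\]
Along a subsequence, $u(s_n+\cdot)\to v$ in $C([0,\ell+1];L^2)$. The difference quotients converge to $\partial_tv$ as distributions, which gives the first bound.

In particular $\partial_tv\in L^2_tL^p_{\rm loc}(\bar\Omega)$, so $v\in C_tL^p_{\rm loc}(\bar\Omega)$. For almost every $t$, $v(t)$ solves the Dirichlet problem
\[
\Delta v-\mu|v|^{4/d}v=-i\partial_tv.
\]
The potential is bounded in $L^{(d+2)/2}_{\rm loc}$ uniformly in $t\in[0,\ell]$, and $\frac{d+2}2>\max(2,\frac d2)$. Elliptic regularity gives $v\in L^2_tH^2_{\rm loc}(\bar\Omega)$.

Multiplying the equation by $\zeta^2\bar v$, where $\zeta$ is a cutoff, we get
\[
\int\zeta^2|\nabla v|^2\lesssim\int\zeta^2|v||\partial_tv|+\|v\|_p^p+\int|\nabla\zeta|^2|v|^2 .
\]
This gives the first bound in \eqref{en}. When $\zeta$ is adapted to the annulus, the first term on the right is at most $C\rho\|(1-\chi)\partial_tv\|_{2^*}\|v\|_{L^2(|x|>\rho/2)}$. The last factor is $o_\rho(1)$ uniformly on $\mathcal K$, and the second bound follows.
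\end{proof}

\begin{thm}\label{T:obstacle}
Scenario {\rm(1)} cannot occur.
\end{thm}

\begin{proof}
Let $\psi$ be smooth and nondecreasing, with $\psi(r)=r$ for $r\le2$ and $\psi$ constant for $r\ge3$. Let $0\le\phi\le1$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For large $R$ and $\rho\ge3R$, and for $v$ as in Lemma \ref{L:reg}, put
\[
Z(x)=R\,\psi\Big(\frac{|x|}R\Big)\phi\Big(\frac{|x|}\rho\Big)\frac x{|x|},\qquad\MM(t)=2\Im\int_\Omega\bar v\,Z\cdot\nabla v\,dx .
\]
Since $v\in L^2_tH^2_{\rm loc}\cap H^1_tL^2_{\rm loc}$, the virial identity holds:
\[
\MM'=4\Re\int\partial_jZ_k\,\partial_jv\,\partial_k\bar v-\int(\Delta\operatorname{div}Z)|v|^2+\frac{4\mu}{d+2}\int(\operatorname{div}Z)|v|^p+2\int_\Sigma(Z\cdot n)|\partial_nv|^2 .
\]
The boundary term is nonnegative, because $x\cdot n\ge0$. The matrix $\nabla Z$ is the identity for $|x|\le2R$. It is nonnegative for $|x|\le\rho$, and it is $O(R/\rho)$ for $\rho\le|x|\le2\rho$. Also $|\operatorname{div}Z|\lesssim1$ and $|\Delta\operatorname{div}Z|\lesssim R^{-2}$. Apply \eqref{GN} to $\phi(|x|/R)v\in H^1(\R^d)$, whose mass is at most $M_c<M_*$. We obtain
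\[
\MM'\ge c\|v\|_p^p-C\int_{|x|>R}|v|^p-\frac C{R^2}-\frac{CR}\rho\int_{\rho<|x|<2\rho}|\nabla v|^2 .
\]

By \eqref{en}, there are $t_1\in[0,\ell/4]$ and $t_2\in[3\ell/4,\ell]$ with $|\MM(t_j)|\le C(R,\rho)$. Integrate over $[t_1,t_2]$. The compactness recorded at the end of Subsection \ref{S:prop} and \eqref{en} give, for large $\ell$,
\[
2C(R,\rho)\ge\big(c'-o_R(1)-R\,o_\rho(1)\big)\ell,\qquad c'>0 .
\]
Choosing $R$, then $\rho$, and then $\ell$ large, we reach a contradiction.
\end{proof}

Theorems \ref{T:cascade}, \ref{T:wall} and \ref{T:obstacle} exclude all the scenarios of Theorem \ref{T:red}. Hence $M_c\ge M_*$, and Theorem \ref{T:main} and Corollary \ref{C:odd} are proved.

\appendix
\section{Boundary traces near the glancing set}
\begin{proof}[\textbf{Proof of Lemma \ref{L:trace}}]
For bounded $\omega$ the lemma follows from elliptic regularity. Let $\omega=h^{-2}$ with $h$ small, and normalize the $L^2$ norm of $\phi$ to be $1$. Then $h\nabla\phi$ is bounded in $L^2$ near $\Sigma$. We must bound $(h\W)^{1/2}\phi$ in case (i), and $(h\W)^{-1/2}h\partial_n\phi$ in case (ii), in $L^2(\Sigma)$.

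\textbf{Step 1: reduction to a bounded operator.} Use the coordinates $x=y+rn(y)$, where $y\in\Sigma$ and $|r|<r_0$, and write $dx=j\,dr\,dy$. The variable $r$ ranges over $(-r_0,r_0)$ in case (i) and over $(0,r_0)$ in case (ii). In this appendix, $\|\cdot\|$ and $\la\cdot,\cdot\ra$ refer to $L^2(\Sigma)$, and $\int$ means integration in $r$. Derivatives in $r$ are denoted by a prime or by a subscript $r$.

Let $z=\chi(r)j^{1/2}\phi$, where $\chi$ is a cutoff equal to $1$ near $0$. Then
\[
h^2z''+(1-h^2B(r))z=hf_0,\qquad\int\|f_0\|^2\lesssim1 .
\]
Here $B(r)$ is a self-adjoint elliptic operator of second order on $\Sigma$. After moving a bounded potential into $f_0$, we have $B(0)=-\Delta_\Sigma$. By strict convexity, the principal symbol $b$ of $B$ satisfies $\partial_rb\le-cb$.

Let $\beta\in C_c^\infty(\R)$ equal $1$ on $[-1,2]$, and put $v=\beta(h^2B)z$. The $r$-derivatives of $\beta(h^2B)$ are bounded by the semiclassical functional calculus \cite{Zw}. So $v$ and $z-v$ satisfy equations of the same form as $z$.

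The part $z-v$ is elliptic. In case (i), pairing its equation with $z-v$ shows that its semiclassical $H^1$ norm is $O(h)$. Its trace is then $O(h^{1/2})$ in semiclassical $H^{1/2}(\Sigma)$, which suffices. In case (ii), pairing the equation for $z$ with $z'$ gives Rellich's bound $\|hz'(0)\|\lesssim1$. This suffices because $h\W\gtrsim1$ on the range of $1-\beta(h^2B(0))$.

Let $P(r)=p_0(h^2B(r))$, where $p_0$ is smooth, nonincreasing, constant near $\pm\infty$, and equal to $1-s$ on $\supp\beta$. With $q=hv'$,
\begin{equation}\label{sys}
hq'=-Pv+hf,\qquad\int\|v\|^2+\|f\|^2\lesssim1 .
\end{equation}
The symbol of $P'$ is positive where the symbol of $P$ vanishes. So G\aa rding's inequality gives
\begin{equation}\label{gard}
P'\ge c-CP^2 .
\end{equation}
Let $\eps=Ah^{2/3}$, where $A$ is a large constant and $h$ is so small that $\eps\le1$. Put $[\lambda]=(\lambda^2+\eps^2)^{1/2}$ and $\Lambda=[P]$. At $r=0$, on the range of $\beta(h^2B)$, we have $h\W\approx_A\Lambda^{1/2}$. It remains to prove
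\begin{equation}\label{goal}
\|\Lambda^{1/4}v(0)\|\lesssim1\ \text{ in case (i)},\qquad\|\Lambda^{-1/4}q(0)\|\lesssim1\ \text{ in case (ii)}.
\end{equation}

\textbf{Step 2: calculus.} Let $S^m$ be the class of functions with $|a^{(k)}(\lambda)|\lesssim_k[\lambda]^{m-k}$. Let $T(r)$ be a smooth family of semiclassical pseudodifferential operators of order zero. Then $h^{-k}\ad_P^kT$ is again such a family. For $a\in S^m$,
\begin{equation}\label{exp}
Ta(P)\sim\sum_{k\ge0}\frac{(-1)^k}{k!}a^{(k)}(P)\ad_P^kT,\qquad
\partial_ra(P)\sim\sum_{k\ge0}\frac{(-1)^k}{(k+1)!}a^{(k+1)}(P)\ad_P^kP' .
\end{equation}
To see this, cut $a$ off outside a fixed neighborhood of the spectrum of $P$ and write $a(P)=\int\hat a(\sigma)e^{i\sigma P}d\sigma$. Then apply Taylor's formula to $e^{-i\sigma P}Te^{i\sigma P}$, and to the integrand in $\partial_re^{i\sigma P}=ie^{i\sigma P}\int_0^\sigma e^{-isP}P'e^{isP}ds$. The remainder after $k$ terms is $O(h^k\eps^{-k-C})$, with $C$ independent of $k$. The same holds for any fixed number of its $r$-derivatives. Since $h/\eps\le h^{1/3}$, the remainders are negligible for large $k$.

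Let $\OO^m$ denote the families that are finite sums of terms $a(P)T$, with $a\in S^m$, up to errors of arbitrarily high order in $h$. By \eqref{exp},
\[
\OO^m\OO^{m'}\subset\OO^{m+m'},\qquad\partial_r\OO^m\subset\OO^{m-1},
\]
and for $a\in S^m$,
\[
[a(P),T]\in h\OO^{m-1},\qquad\partial_ra(P)-a^{(1)}(P)P'\in h\OO^{m-2}.
\]
Elements of $\OO^0$ are bounded. Since $h=A^{-3/2}\eps^{3/2}$, elements of $h\OO^{-3/2}$ are bounded too. All these bounds are uniform in $A\ge1$. We abbreviate $a(P)$ to $a$.

For a real symbol $\theta$, differentiate $h\Re\la\theta q,v\ra-\frac{h^2}2\la\theta_rv,v\ra$ using \eqref{sys}, and integrate. There is no boundary term, because $v(0)=0$ in case (ii). We get
\begin{equation}\label{ell}
\int\la\theta q,q\ra-\la P\theta v,v\ra=\int\frac{h^2}2\la\theta_{rr}v,v\ra-h\Re\la\theta f,v\ra .
\end{equation}
The choice $\theta=[\lambda]^{-1}$ gives
\begin{equation}\label{q}
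\int\|\Lambda^{-1/2}q\|^2\lesssim1 .
\end{equation}

\textbf{Step 3: an almost monotone energy.} Let
\[
a(\lambda)=\eps^{1/2}\int_0^1[s^2\lambda]^{-1}ds .
\]
Then $a\in S^{-1/2}$ and $a\approx[\lambda]^{-1/2}$. An integration by parts gives $a+2\lambda a^{(1)}=\eps^{1/2}[\lambda]^{-1}$. Define
\[
\EE(r)=\la aq,q\ra+\la Pav,v\ra-h\Re\la a_rv,q\ra+\tfrac{h^2}2\la a_{rr}v,v\ra .
\]
By \eqref{sys},
\[
\EE'=\Re\big\la\big((Pa)_r+Pa_r+\tfrac{h^2}2a_{rrr}\big)v,v\big\ra+\Re\la f,2aq-ha_rv\ra .
\]
Step 2 shows that
\[
(Pa)_r+Pa_r-\eps^{1/2}\Lambda^{-1/2}P'\Lambda^{-1/2}\in h\OO^{-3/2},\qquad h^2|\la a_{rrr}v,v\ra|\lesssim A^{-3}\eps^{1/2}\|\Lambda^{-1/2}v\|^2 .
\]
For large $A$, \eqref{gard} therefore yields
\begin{equation}\label{mono}
\EE'\ge\tfrac c2\,\eps^{1/2}\|\Lambda^{-1/2}v\|^2-C\big(\|v\|^2+\|f\|^2+\|\Lambda^{-1/2}q\|^2\big).
\end{equation}
Integrating over $(0,r_0)$ and using \eqref{q}, we obtain $\EE(0)\le C$ in both cases. In case (ii) we have $\EE(0)=\la aq,q\ra|_{r=0}$, and \eqref{goal} follows.

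\textbf{Step 4: case (i).} Integrating \eqref{mono} over $(-r_0,r_0)$ gives
\begin{equation}\label{mor}
\int\|\Lambda^{-1/2}v\|^2\lesssim\eps^{-1/2}.
\end{equation}
Now take $\theta=1-\lambda/[\lambda]\in S^0$. It satisfies $0<\theta<2$ and $-\lambda\theta=[\lambda]\theta-\eps^2[\lambda]^{-1}$. By \eqref{ell} and \eqref{mor},
\begin{equation}\label{neg}
\int\|\theta^{1/2}q\|^2+\|(\Lambda\theta)^{1/2}v\|^2\lesssim h+(\eps^2+h^2\eps^{-1})\int\|\Lambda^{-1/2}v\|^2\lesssim_Ah .
\end{equation}
Let $g=([\lambda]-\lambda)a=[\lambda]\theta a\in S^{1/2}$. Then $|g|\lesssim[\lambda]^{1/2}\theta$ and $|g^{(1)}|\lesssim[\lambda]^{-1/2}\theta$. By Step 2,
\[
\big|\la gv,v\ra'\big|\lesssim h^{-1}\|\theta^{1/2}q\|\,\|(\Lambda\theta)^{1/2}v\|+\|\Lambda^{-1/2}v\|\,\|\theta v\|+\|v\|^2 .
\]
By \eqref{mor} and \eqref{neg}, the integral of the right side is $O_A\big(1+\eps^{-1/4}(h/\eps)^{1/2}\big)=O_A(1)$. Hence $\la gv,v\ra\lesssim_A1$ at $r=0$. Finally,
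\begin{align*}
\EE+\la gv,v\ra&=\la aq,q\ra+\la\Lambda av,v\ra-h\Re\la a_rv,q\ra+\tfrac{h^2}2\la a_{rr}v,v\ra\\
&\ge(c-CA^{-3/2})\big(\|\Lambda^{-1/4}q\|^2+\|\Lambda^{1/4}v\|^2\big).
\end{align*}
Fixing $A$ large and setting $r=0$ proves \eqref{goal} in case (i).
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} J. Avron, I. Herbst, \emph{Spectral and scattering theory of Schr\"odinger operators related to the Stark effect}, Comm. Math. Phys. \textbf{52} (1977), 239--254.
\bibitem{BV} P. B\'egout, A. Vargas, \emph{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. \textbf{359} (2007), 5257--5282.
\bibitem{BGT} N. Burq, P. G\'erard, N. Tzvetkov, \emph{On nonlinear Schr\"odinger equations in exterior domains}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{21} (2004), 295--318.
\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, Amer. Math. Soc., 2003.
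\bibitem{CK} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001), 409--425.
\bibitem{D1} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical nonlinear Schr\"odinger equation when $d\ge3$}, J. Amer. Math. Soc. \textbf{25} (2012), 429--463.
\bibitem{D2} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. \textbf{285} (2015), 1589--1618.
\bibitem{Fr} F. G. Friedlander, \emph{The wave front set of the solution of a simple initial-boundary value problem with glancing rays}, Math. Proc. Cambridge Philos. Soc. \textbf{79} (1976), 145--159.
\bibitem{Ga} J. Galkowski, \emph{The $L^2$ behavior of eigenfunctions near the glancing set}, Comm. Partial Differential Equations \textbf{41} (2016), 1619--1648.
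\bibitem{HHK} M. Hadac, S. Herr, H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{26} (2009), 917--941.
\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem{IK} A. Ionescu, C. Kenig, \emph{Well-posedness and local smoothing of solutions of Schr\"odinger equations}, Math. Res. Lett. \textbf{12} (2005), 193--205.
\bibitem{Iv} O. Ivanovici, \emph{On the Schr\"odinger equation outside strictly convex obstacles}, Anal. PDE \textbf{3} (2010), 261--293.
\bibitem{Ka} T. Kato, \emph{Wave operators and similarity for some non-selfadjoint operators}, Math. Ann. \textbf{162} (1966), 258--279.
\bibitem{KT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. \textbf{120} (1998), 955--980.
\bibitem{KM} C. Kenig, F. Merle, \emph{Global well-posedness, scattering and blow-up for the energy-critical, focusing, non-linear Schr\"odinger equation in the radial case}, Invent. Math. \textbf{166} (2006), 645--675.
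\bibitem{KPV} C. Kenig, G. Ponce, L. Vega, \emph{Small solutions to nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{10} (1993), 255--288.
\bibitem{KTV} R. Killip, T. Tao, M. Visan, \emph{The cubic nonlinear Schr\"odinger equation in two dimensions with radial data}, J. Eur. Math. Soc. \textbf{11} (2009), 1203--1258.
\bibitem{KVZ} R. Killip, M. Visan, X. Zhang, \emph{The mass-critical nonlinear Schr\"odinger equation with radial data in dimensions three and higher}, Anal. PDE \textbf{1} (2008), 229--266.
\bibitem{KVZ5} R. Killip, M. Visan, X. Zhang, \emph{Quintic NLS in the exterior of a strictly convex obstacle}, Amer. J. Math. \textbf{138} (2016), 1193--1346.
\bibitem{KVZ3} R. Killip, M. Visan, X. Zhang, \emph{The focusing cubic NLS on exterior domains in three dimensions}, Appl. Math. Res. Express (2016), 146--180.
\bibitem{KoT} H. Koch, D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. \textbf{58} (2005), 217--284.
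\bibitem{LiSZ} D. Li, H. Smith, X. Zhang, \emph{Global well-posedness and scattering for defocusing energy-critical NLS in the exterior of balls with radial data}, Math. Res. Lett. \textbf{19} (2012), 213--232.
\bibitem{Liu} X. Liu, \emph{Global well-posedness and scattering for the mass-critical NLS with an inverse-square potential}, arXiv:2612.07336.
\bibitem{LMZ} X. Liu, C. Miao, J. Zheng, \emph{Global well-posedness and scattering for mass-critical inhomogeneous NLS when $d\ge3$}, arXiv preprint, December 2024.
\bibitem{LSZ} X. Liu, Y. Song, J. Zheng, \emph{Scattering theory for the defocusing 3d NLS in the exterior of a strictly convex obstacle}, arXiv:2412.13215.
\bibitem{MMZ} C. Miao, J. Murphy, J. Zheng, \emph{Scattering for the non-radial inhomogeneous NLS}, Math. Res. Lett. \textbf{28} (2021), 1481--1504.
\bibitem{PV} F. Planchon, L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.
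\bibitem{ST} G. Staffilani, D. Tataru, \emph{Strichartz estimates for a Schr\"odinger operator with nonsmooth coefficients}, Comm. Partial Differential Equations \textbf{27} (2002), 1337--1372.
\bibitem{TVZ} T. Tao, M. Visan, X. Zhang, \emph{Global well-posedness and scattering for the defocusing mass-critical nonlinear Schr\"odinger equation for radial data in high dimensions}, Duke Math. J. \textbf{140} (2007), 165--202.
\bibitem{TVZmin} T. Tao, M. Visan, X. Zhang, \emph{Minimal-mass blowup solutions of the mass-critical NLS}, Forum Math. \textbf{20} (2008), 881--919.
\bibitem{Ta} D. Tataru, \emph{On the regularity of boundary traces for the wave equation}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{26} (1998), 185--206.
\bibitem{We} M. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. \textbf{87} (1983), 567--576.
\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Graduate Studies in Mathematics 138, Amer. Math. Soc., 2012.
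\end{thebibliography}
\end{document}
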